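\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\bs}{\backslash}
\newcommand{\half}{\tfrac12}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\aabs}[1]{\lVert#1\rVert}
\newcommand{\pair}[1]{\langle#1\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
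\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fourier--Jacobi periods on general linear groups]{The global twisted Gan--Gross--Prasad conjecture for Fourier--Jacobi periods on general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of number fields, $\mu$ a conjugate symplectic Hecke character of $E$, and $\Pi$ a cuspidal representation of $\GL_n(\bA_E)$. We prove that $L(\frac12,\Pi\times\Pi^{\sfc,\vee}\otimes\mu^{-1})$ is nonzero if and only if $\Pi$ has a nonzero Fourier--Jacobi period over some unitary subgroup $\U(V)$, and that $V$ is then unique. We also prove the Ichino--Ikeda type formula for these periods conjectured by Gan, Gross and Prasad. There is no local hypothesis on $E/F$ or $\Pi$, not even temperedness. The proof uses no trace formula. It computes in two ways the period of a pseudo-Eisenstein series on $\GL_{2n}$.
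\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The conjectures of Gan, Gross and Prasad~\cite{GGP1} predict that certain periods of automorphic forms on classical groups are governed by central $L$-values. Ichino and Ikeda~\cite{II} showed how to sharpen such a prediction into an identity. For unitary groups both statements are now theorems. The Bessel case was completed in~\cite{BPLZZ,BPCZ,BPC}, and the Fourier--Jacobi case by Boisseau, Lu and Xue~\cite{BLX1,BLX3}. In each case the proof compares two relative trace formulae.

The Fourier--Jacobi period in equal rank is attached to the diagonal subgroup $\U(V)$ of $\U(V)\times\U(V)$, where $V$ is a skew-Hermitian space for a quadratic extension $E/F$. In~\cite{GGP2}, Gan, Gross and Prasad proposed to replace the product by the points of $\U(V)$ over a quadratic extension of $F$. Their first example takes this extension to be $E$ itself, which gives the pair
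\[
\U(V)\subset\GL(V).
\]
Unlike the other cases, this one concerns an arbitrary cuspidal representation of a general linear group, with no self-duality of any kind. The global conjectures were checked for $\dim V=1$ in~\cite{GGP2}. D.~Wang~\cite{Wang} developed a comparison of relative trace formulae and proved them under unramifiedness assumptions on $E/F$ and local conditions on the representation. Lu, Wang and Zhang~\cite{LWZ} carried the trace formula approach to the twisted conjectures further, allowing ramification, still under local assumptions.

In this paper we prove the nonvanishing criterion and the period formula for $\U(V)\subset\GL(V)$, for all quadratic extensions of number fields and all cuspidal representations.

\subsection{Twisted Fourier--Jacobi periods}

Let $\sfc$ be the nontrivial automorphism of $E/F$ and $\eta$ the associated quadratic character of $\bA^\times=\bA_F^\times$. Fix a nontrivial character $\psi$ of $F\bs\bA$ and a character $\mu$ of $E^\times\bs\bA_E^\times$ extending $\eta$. Put $G=\Res_{E/F}\GL_n$. Let $\Pi$ be an irreducible unitary cuspidal representation of $G(\bA)$. We write
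\[
\cL(s,\Pi)=L(s,\Pi\times\Pi^{\sfc,\vee}\otimes\mu^{-1})
\]
for the completed Rankin--Selberg $L$-function.

Let $V$ be a skew-Hermitian space of dimension $n$ over $E$. A basis of $V$ embeds $\U(V)$ in $G$. The Weil representation $\omega_V=\omega_{V,\psi,\mu}$ of $\U(V)(\bA)$ gives theta functions $\theta(h,\phi)$, and the period of~\cite{GGP2} is
\[
\cP_V(\varphi,\phi)=\int_{\U(V)(F)\bs\U(V)(\bA)}\varphi(h)\overline{\theta(h,\phi)}\rd h,
\qquad \varphi\in\Pi,\ \phi\in\omega_V .
\]

\begin{theorem}\label{thm:GGP}
The following are equivalent.
\begin{enumerate}
\item $\cL(\frac12,\Pi)\neq0$.
\item There is a skew-Hermitian space $V$ of dimension $n$ with $\cP_V\neq0$.
\end{enumerate}
When they hold, $V$ is unique up to isomorphism.
\end{theorem}

To state the formula, we use Tamagawa measures and the Petersson product of Subsection~\ref{subsec:measures}. We factor the inner products on $\Pi$ and $\omega_V$ and the measure on $\U(V)(\bA)$ into local ones, giving volume one to almost all hyperspecial subgroups. Put
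\[
\Delta_G=\Res_{s=1}\zeta_E(s)\prod_{i=2}^n\zeta_E(i),\qquad \Delta_U=\prod_{i=1}^nL(i,\eta^i),
\]
with local factors $\Delta_{G,v}=\prod_{i=1}^n\zeta_{E_v}(i)$ and $\Delta_{U,v}$. When $\Pi_v$ is tempered, define
\begin{align*}
\cI_v(\varphi,\varphi',\phi,\phi')&=\int_{\U(V)(F_v)}\pair{\Pi_v(u)\varphi,\varphi'}\,\overline{\pair{\omega_V(u)\phi,\phi'}}\rd u,\\
\cI_v^\#&=\frac{\Delta_{U,v}}{\Delta_{G,v}}\cdot\frac{L(1,\Pi_v\times\Pi_v^\vee)}{\cL(\frac12,\Pi_v)}\cdot\cI_v .
\end{align*}
By Proposition~\ref{prop:local}, $\cI^\#_v$ continues holomorphically in the exponents of $\Pi_v$ to every local component of a cuspidal representation. By Proposition~\ref{prop:Iunram} it equals $1$ on unramified data, as predicted in~\cite[Conjecture~2.4]{GGP2}.

\begin{theorem}\label{thm:II}
For every $V$ and all factorizable $\varphi,\varphi'\in\Pi$ and $\phi,\phi'\in\omega_V$,
\[
\cP_V(\varphi,\phi)\overline{\cP_V(\varphi',\phi')}
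=\frac{\Delta_G}{\Delta_U}\cdot\frac{\cL(\frac12,\Pi)}{\Res_{s=1}L(s,\Pi\times\Pi^\vee)}
\prod_v\cI_v^\#(\varphi_v,\varphi'_v,\phi_v,\phi'_v).
\]
\end{theorem}

For tempered $\Pi$ this is~\cite[Conjecture~2.7]{GGP2}. It implies a positivity statement of the kind that Lapid and Rallis~\cite{LR} proved for self-dual representations.

\begin{coro}\label{coro:pos}
Suppose that $\Pi_v$ is tempered at the Archimedean and dyadic places and at the places where $E/F$, $\psi$, $\mu$ or $\Pi$ ramifies. Then $\cL(\frac12,\Pi)\geq0$.
\end{coro}

\begin{remark}
By Theorem~\ref{thm:II}, $\cP_V\ne0$ if and only if $\cL(\frac12,\Pi)\neq0$ and $\cI_v^\#\neq0$ for all $v$. In~\cite[Conjecture~2.2]{GGP2} the local condition is written as $\Hom_{\U(V)(F_v)}(\Pi_v,\omega_{V,v})\neq0$. That wording follows from Theorem~\ref{thm:GGP} wherever one knows that at most one local space $V_v$ satisfies the condition. This is part of the local conjecture~\cite[Conjecture~2.1]{GGP2}, which we neither use nor prove.
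\end{remark}

\subsection{The doubling argument}

Let $\bV=V\oplus V^-$ be the doubled space. We integrate over $\U(\bV)$, against a theta function, a pseudo-Eisenstein series on $\GL(\bV)$ built from
\[
I(s)=\Pi\abs{\cdot}^{s/2}\times(\Pi^\sfc\otimes\mu)\abs{\cdot}^{-s/2}.
\]
The integral unfolds along the $\U(\bV)$-orbits of $n$-dimensional subspaces of $\bV$, and two kinds of orbit survive.

The open orbit of $V$ contributes $\cP_V\otimes\overline{\cP_V}$ times an Euler product, which turns out to be
\[
\frac{L(s+\frac12,\Pi\times\Pi^\vee)}{\cL(s+1,\Pi)} .
\]
This has a pole at $s=\frac12$, where the Eisenstein series itself is regular. The closed orbit of Lagrangian subspaces contributes the Petersson product, at $s=-\frac12$.

The functional equation exchanges these two points. It forces the residue of the open term to equal the closed term composed with the intertwining operator $M(\frac12)$, whose normalizing factor is $\cL(\frac12,\Pi)/\cL(\frac32,\Pi)$. The local integrals $\cI_v$ appear by a change of variables, because the Lagrangians transversal to $V$ are the graphs of elements of $\U(V)$. This gives Theorem~\ref{thm:II}. If we start instead from $V_1\oplus V_2^-$ with $V_1\not\simeq V_2$, there is no Lagrangian. The residue must then vanish, which gives the uniqueness of $V$.

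The terms in this expansion are intertwining periods in the sense of Jacquet, Lapid and Rogawski~\cite{JLR}. The principle that closed orbits account for the poles of open intertwining periods goes back to that work. Matringe, Offen and Yang~\cite{MOY} used it to obtain local-global criteria for linear and Galois periods. In their setting the period lies on the closed orbit and the inner product on the open one; here the roles are reversed. Open and closed periods for $\U(V)\subset\GL(V)$, without the Weil representation, were studied by Feigon, Lapid and Offen~\cite{FLO}. The geometry of $\bV$ is that of the doubling method of Piatetski-Shapiro and Rallis~\cite{PSR}, and our unramified computation adapts the method of Casselman and Shalika~\cite{CS}.

\subsection{Organization of the paper}

Sections~\ref{sec:notation} and~\ref{sec:prelim} fix the notation and state the results that we quote. Section~\ref{sec:closed} treats the local closed period and Section~\ref{sec:unram} the unramified open period. The global argument and the proofs of the theorems are in Section~\ref{sec:global}.

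\section{Notation and conventions}\label{sec:notation}

\subsection{Fields}
For a place $v$ of $F$ we put $E_v=E\otimes_FF_v$. The symbol $\abs{\cdot}$ denotes the normalized absolute value of $\bA_E^\times$ or $E_v^\times$, and $\abs{\cdot}_F$ that of $F_v$. At a split place, an $L$-factor over $E_v$ is a product of two factors. The character $\mu$ is unitary and $\mu^\sfc=\mu^{-1}$. We call $v$ \emph{good} if it is finite, odd and unramified in $E$, and $\psi_v$ and $\mu_v$ are unramified. Partial Euler products carry a superscript $S$.

\subsection{Groups}
Skew-Hermitian spaces are nondegenerate, and $V^-$ is $V$ with the opposite form. We write $\GL(V)$ for the restriction of scalars to $F$, and $g^*$ for the adjoint of $g\in\GL(V)$. If $\dim V=n$ we identify $\GL(V)$ with $G$ by a rational basis. The choice does not affect the nonvanishing of $\cP_V$. We put $[H]=H(F)\bs H(\bA)$ and use the heights $\aabs{\cdot}$ and $\aabs{\cdot}_P$ of~\cite[\S3.2]{BLX1}.

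Representations are smooth. At Archimedean places they are Fr\'echet of moderate growth, and tensor products are completed. Parabolic induction is normalized. For general linear groups it is denoted by $\times$, the first factor acting on the smallest subspace of the flag.

\subsection{Measures}\label{subsec:measures}
Adelic groups carry Tamagawa measures, as in~\cite[\S2.4]{BLX1}. A rational invariant volume form on $H$ and the character $\psi$ determine measures $\mathrm{d}h_v$. For a large finite set $S$ of places, the Tamagawa measure is
\begin{equation}\label{eq:tamagawa}
\mathrm{d}h=(\Delta_H^S)^{-1}\prod_{v\in S}\mathrm{d}h_v\prod_{v\notin S}\mathrm{d}^\circ h_v ,
\end{equation}
where $\mathrm{d}^\circ h_v$ gives volume one to the integral points. The constant $\Delta_H^S$ is $1$ for unipotent groups. For $G$ and $\U(V)$ it is the partial version of $\Delta_G$ and $\Delta_U$. We use $\mathrm{d}h_v$ in Section~\ref{sec:closed} and $\mathrm{d}^\circ h_v$ in Section~\ref{sec:unram}.

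The Petersson product is the integral over $A_G^\infty\bs[G]$. Here $A_G^\infty$ is the group of positive real scalars, with the measure $\mathrm{d}\log\abs{\det}$. This quotient has volume one.

\section{Preliminaries}\label{sec:prelim}

\subsection{Weil representations}\label{subsec:weil}
We use the following standard properties; see~\cite{Kudla} and~\cite[\S\S4.4, 8.1]{BLX1}. Inner products are the $L^2$-products in Schr\"odinger models. Theta functions have moderate growth.

\begin{enumerate}
\item[(W1)] The restriction of $\omega_{V_1\oplus V_2}$ to $\U(V_1)\times\U(V_2)$ is $\omega_{V_1}\otimes\omega_{V_2}$, and $\omega_{V^-}=\overline{\omega_V}\otimes(\mu\circ\det)$. Both identifications respect theta functions.

\item[(W2)] Let $X\subset V$ be isotropic and $V_0=X^\perp/X$. Evaluation at $0$ in the mixed model is a map $\ev:\omega_V\to\omega_{V_0}$. If $p$ stabilizes $X$ and acts by $a$ on $X$ and by $u$ on $V_0$, then
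\[
\ev(\omega_V(p)\Phi)=\mu(\det a)\abs{\det a}^{1/2}\omega_{V_0}(u)\ev(\Phi).
\]
Globally, the constant term of $\theta(h,\Phi)$ along the pointwise stabilizer of $X^\perp$ is $\theta(1,\ev(\omega_V(h)\Phi))$. For the diagonal Lagrangian of $V\oplus V^-$ we have $\ev(\phi\otimes\overline{\phi'})=\pair{\phi,\phi'}$.

\item[(W3)] If $v$ splits into $w,w'$, then $\U(V)(F_v)=\GL(V_w)$ acts on Schwartz functions of row vectors by $\omega_V(h)\phi(y)=\mu_w(\det h)\abs{\det h}_F^{1/2}\phi(yh)$.

\item[(W4)] At a good place, a self-dual lattice $\Lambda$ determines up to a scalar a unit vector $\phi_\Lambda$, fixed by the stabilizer of $\Lambda$. It is the characteristic function of the integral points in any model adapted to $\Lambda$. If $v$ is inert and $\dim V=1$, the space of $\U(V)$-fixed vectors is $\C\phi_\Lambda$ if $V$ has a self-dual lattice $\Lambda$, and is zero otherwise~\cite[Theorem~3.1]{GGP2}.
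\end{enumerate}

Fix $v$ and let $\Xi$ be the Harish-Chandra function of $G(F_v)$. Let $K_U$ be a special maximal compact subgroup of $\U(V)(F_v)$. In the models above, the matrix coefficients of $\omega_V$ are bounded, continuously in the vectors, by a $K_U$-bi-invariant function $\kappa(u)$ that decays like a negative power of $\aabs{u}$. On the positive chamber of $\U(V)$, the function $\Xi$ is the inverse of the volume density up to logarithmic factors. So for some $\epsilon>0$,
\begin{equation}\label{eq:conv}
\int_{\U(V)(F_v)}\Xi(u)\kappa(u)\aabs{u}^\epsilon\rd u<\infty .
\end{equation}
In particular $\cI_v$ converges absolutely for tempered $\Pi_v$, cf.~\cite[\S2.3]{GGP2}.

\subsection{Local representations and intertwining operators}\label{subsec:reps}
Let $\cR_v$ be the class of representations of $G(F_v)$ of the form
\[
\Pi_\lambda=\delta_1\abs{\cdot}^{\lambda_1}\times\dots\times\delta_r\abs{\cdot}^{\lambda_r},
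\qquad \delta_i\text{ square integrable},\quad \abs{\Re\lambda_i}<\half .
\]
At a split place we mean a pair of such representations. They are irreducible and do not depend on the order of the factors. They are tempered when $\lambda$ is imaginary. Every local component of a unitary cuspidal representation lies in $\cR_v$~\cite{JS}.

We need two facts on standard intertwining operators.
\begin{enumerate}
\item[(M1)] Let $\delta,\delta'$ be square integrable. The operator $\delta\abs{\cdot}^z\times\delta'\to\delta'\times\delta\abs{\cdot}^z$, divided by $L(z,\delta\times\delta'^\vee)$, is holomorphic for $\Re z>-1$ and bijective for $\abs{\Re z}<1$~\cite[I.6.3]{MW1}.
\item[(M2)] On a given flat section, a local intertwining operator is rational in $q_v^{-s}$ if $v$ is finite. If $v$ is Archimedean, then on any vertical strip it becomes holomorphic and of polynomial growth after multiplication by a nonzero polynomial~\cite[\S10.1]{Wal}.
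\end{enumerate}

Completed Rankin--Selberg $L$-functions of unitary cuspidal representations are holomorphic for $0<\Re s<1$. The partial ones have finitely many poles, have polynomial growth in vertical strips, and do not vanish for $\Re s>1$. The function $L^S(s,\Pi\times\Pi^\vee)$ has a simple pole at $s=1$ and no other pole with $\Re s>0$. See~\cite{JS,MW1,GS}.

\subsection{Open periods}\label{subsec:open}
Here we work over $F_v$. Let $W=W_1\oplus\dots\oplus W_r$ be an orthogonal decomposition of a skew-Hermitian space. Let $P\subset\GL(W)$ stabilize the flag $W_1\subset W_1\oplus W_2\subset\cdots$. Then $P\,\U(W)$ is open and $P\cap\U(W)=M_U:=\prod_i\U(W_i)$.

Let $\tau$ be a representation of $\prod_i\GL(W_i)$. An \emph{invariant form} on $\tau$ is a continuous $M_U$-invariant form $\ell(x,\Phi)$, linear in $x\in\tau$ and antilinear in $\Phi\in\omega_W$. Twisting the factors of $\tau$ by powers of $\abs{\det}$ does not change this notion. The \emph{open period} attached to $\ell$ is
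\[
J_\ell(f,\Phi)=\int_{M_U\bs\U(W)}\ell(f(h),\omega_W(h)\Phi)\rd h,\qquad f\in\Ind_P^{\GL(W)}\tau .
\]
By Fubini's theorem, absolutely convergent open periods are compatible with induction in stages.

For $x\in\tau$ and a real function $\xi\in C_c^\infty(\U(W))$, let $f_{\xi,x}$ be the section supported on $P\,\U(W)$ with
\[
f_{\xi,x}(h)=\int_{M_U}\xi(mh)\tau(m)^{-1}x\rd m,\qquad h\in\U(W).
\]
Its support is compact in the open orbit, and for every $\ell$ we have
\begin{equation}\label{eq:test}
J_\ell(f_{\xi,x},\Phi)=\ell(x,\omega_W(\xi)\Phi).
\end{equation}
The vectors $\omega_W(\xi)\Phi$ span $\omega_W$; at Archimedean places this is the theorem of Dixmier and Malliavin~\cite{DM}.

\subsection{The doubled space}\label{subsec:double}
The following notation is used both locally and globally.
\begin{itemize}
\item $V_1$ and $V_2$ are skew-Hermitian spaces of dimension $n$. We put $\bV=V_1\oplus V_2^-$, $\bG=\GL(\bV)$, $\bU=\U(\bV)$ and $\omega=\omega_\bV$.

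\item $L$ is a complement of $V_1$ in $\bV$. If $V_1=V_2$ it is the diagonal, which is Lagrangian, and $Q$ is its stabilizer in $\bU$. Otherwise $L=V_2^-$. We identify $\bV/L$ with $V_1$, and $L$ with $\bV/V_1=V_2$.

\item $P$ and $\bar P$ are the stabilizers of $V_1$ and $L$ in $\bG$. They are opposite, with unipotent radicals $N$ and $\bar N$ and common Levi subgroup $\GL(V_1)\times\GL(V_2)$.

\item $\Pi'$ is the representation $g\mapsto\mu(\det g)\Pi^\vee(g^{*-1})$ of $\GL(V_2)$, so that $\Pi'\simeq\Pi^\sfc\otimes\mu$. We write $B$ for the canonical pairing on $\Pi\otimes\Pi'$. Globally $\Pi'$ consists of the cusp forms $\varphi^\dag(g)=\mu(\det g)\overline{\varphi(g^{*-1})}$ with $\varphi\in\Pi$, and $B(\varphi\otimes\varphi'^\dag)=\pair{\varphi,\varphi'}$.

\item $I(s)$ and $\bar I(s)$ are induced from $\Pi\abs{\cdot}^{s/2}\otimes\Pi'\abs{\cdot}^{-s/2}$ along $P$ and $\bar P$. The operator $M(s):I(s)\to\bar I(s)$ is the continuation of $\int_{\bar N}f(ng)\rd n$. Its normalizing $L$-function is $L(s,\Pi\times\Pi'^\vee)=\cL(s,\Pi)$.

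\item Fix a standard maximal compact subgroup $K$ of $\bG$. If $p\in P$ has Levi components $(a_1,a_2)$ and $k\in K$, put $H(pk)=\frac12\log\abs{\det a_1/\det a_2}$. For $f\in I(\frac12)$, put $f_s=e^{(s-1/2)H}f\in I(s)$.
\end{itemize}

\section{The local theory: the closed period}\label{sec:closed}

In this section $V_1=V_2=V$. We fix a place $v$ and drop it from the notation. Let $\Pi\in\cR_v$.

\subsection{The closed period and matrix coefficients}
The operator $M(s)$ is a product of operators as in (M1), with $z=s+\lambda_i-\lambda_j$. At $s=\frac12$ we have $\Re z>-\frac12$. Therefore
\[
M^\flat=\cL(s,\Pi)^{-1}M(s)\big|_{s=1/2}
\]
is defined, and it is holomorphic in $\lambda$.

An element of $Q$ acting by $a$ on $L$ acts by $a^{*-1}$ on $\bV/L$. For $\bar f\in\bar I(s)$, it multiplies $B(\bar f(h))$ by $\mu(\det a)\abs{\det a}^{n-s}$. The modulus character of $Q$ is $\abs{\det a}^n$. By (W2) we may thus define the \emph{closed period}
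\[
C(\bar f,\Phi)=\int_{Q\bs\bU}B(\bar f(h))\,\overline{\ev(\omega(h)\Phi)}\rd h,\qquad \bar f\in\bar I(\half),\ \Phi\in\omega .
\]

When $\Pi$ is tempered, we put for $x\in\Pi\otimes\Pi'$ and $\Phi\in\omega$
\[
\cI^\flat(x,\Phi)=\cL(\half,\Pi)^{-1}\int_{\U(V)}B((\Pi(u)\otimes1)x)\,\overline{\ev(\omega(u,1)\Phi)}\rd u .
\]
On pure tensors this is $\cL(\frac12,\Pi)^{-1}\cI_v$.

\begin{prop}\label{prop:local}
The form $\cI^\flat$ on $\Pi_\lambda$ extends holomorphically from imaginary $\lambda$ to the region $\abs{\Re\lambda_i}<\frac12$, and so does $\cI^\#$. There is a rational volume form on $\bar N$, independent of $v$, for which
\begin{equation}\label{eq:local}
C(M^\flat f_{\xi,x},\Phi)=\cI^\flat(x,\omega(\xi)\Phi)
\end{equation}
for all $\Pi\in\cR_v$ and all $\xi$, $x$, $\Phi$.
\end{prop}

\begin{proof}
Suppose first that $\Pi$ is tempered. Put $f=f_{\xi,x}\in I(\frac12)$ and consider
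\begin{equation}\label{eq:double}
\int_{Q\bs\bU}\int_{\bar N}B(f(nh))\,\overline{\ev(\omega(h)\Phi)}\rd n\rd h .
\end{equation}
Let $\mathcal{X}$ be the variety of pairs $(L',Y)$, where $L'$ is a Lagrangian and $Y$ is a complement of $L'$. Through $(n,h)\mapsto(h^{-1}L,h^{-1}n^{-1}V_1)$, the expression~\eqref{eq:double} is the integral of a density on $\mathcal{X}$. This density depends $\bU$-equivariantly on $(f,\Phi)$, and it is supported where $Y\in\bU V_1$.

A Lagrangian transversal to $V_1$ is also transversal to $V_1^\perp$, so it is the graph of an element of $\U(V)$. Hence the pairs with $Y\in\bU V_1$ form one open $\bU$-orbit. The stabilizer of $(L,V_1)$ is the diagonal subgroup $\U(V)^\Delta$. By equivariance, \eqref{eq:double} equals
\[
\int_{\U(V)^\Delta\bs\bU}B(f(h))\,\overline{\ev(\omega(h)\Phi)}\rd h
\]
times the Jacobian of the orbit map at the base point. That map is defined over $F$, so the Jacobian is the absolute value of an element of $F^\times$. We rescale the volume form on $\bar N$ to make this element $1$.

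Now integrate first over $\U(V)\times1$. The integral converges absolutely, by~\eqref{eq:conv} and the compactness of the support of $f$ in the open orbit. By~\eqref{eq:test} its value is $\cL(\frac12,\Pi)\cI^\flat(x,\omega(\xi)\Phi)$.

We check that~\eqref{eq:double} also equals $C(M(\frac12)f,\Phi)$. Write the outer integral as one over a maximal compact subgroup $K_\bU$ with $\bU=QK_\bU$, and replace $f$ by $f_s$. For large $\Re s$ the intertwining integral converges in $\Pi\otimes\Pi'$, so the inner integral is $B(M(s)f_s(h))$. The function $H$ is bounded above on $\bar NK_\bU$. The double integral is therefore holomorphic for $\Re s>\frac12$ and continuous up to $s=\frac12$, by dominated convergence. Since $M(s)$ is holomorphic for $\Re s>0$, the identity persists at $s=\frac12$. This proves~\eqref{eq:local} for tempered $\Pi$.

The left side of~\eqref{eq:local} is holomorphic in $\lambda$, and the vectors $\omega(\xi)\Phi$ span $\omega$. This continues $\cI^\flat$ and proves~\eqref{eq:local} in general. Finally $L(1,\Pi_\lambda\times\Pi_\lambda^\vee)$ has no pole in the region, so $\cI^\#$ continues too.
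\end{proof}

\subsection{Nonvanishing}
The next proposition is what produces a space $V$ in Theorem~\ref{thm:GGP}.

\begin{prop}\label{prop:nonzero}
For every $\Pi\in\cR_v$ there are $f\in I(\frac12)$ and $\Phi\in\omega$ with $C(M^\flat f,\Phi)\neq0$.
\end{prop}

\begin{proof}
The orbit $Q\bs\bU$ is a closed submanifold of $\bar P\bs\bG$, so sections can be prescribed freely along it. Fix $\Phi$ with $\ev(\Phi)\ne0$. Then $C(\cdot,\Phi)\neq0$. For tempered $\Pi$ this suffices, since $M^\flat$ is then bijective by (M1). In general we must show that $C(\cdot,\Phi)$ is nonzero on the image of $M^\flat$.

Write $\Pi=\Pi_-\times\Pi_+$, where $\Pi_-$ collects the factors with $\Re\lambda_i<0$. It is induced from the stabilizer of a submodule $X\subset\bV/L$. At a split place the two components of $X$ may have different dimensions, which does not affect the argument. Let $Y_0\subset L$ be the annihilator of $X$, so that $Y_0^\perp/L=X$. Then $\Pi'=\Pi'_+\times\Pi'_-$ is induced from the stabilizer of $Y_0$, with $\Pi'_\pm\simeq\Pi_\pm^\sfc\otimes\mu$.

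Put $a_\pm=\Pi_\pm\abs{\cdot}^{1/4}$ and $b_\pm=\Pi'_\pm\abs{\cdot}^{-1/4}$. Omitting the sign $\times$, we factor $M^\flat$ as
\[
a_-a_+b_+b_-\xrightarrow{M_1}a_-b_+a_+b_-\xrightarrow{M_2}b_+a_-a_+b_-\xrightarrow{M_3}b_+a_-b_-a_+\xrightarrow{M_4}b_+b_-a_-a_+ .
\]
The real parts of the parameters $z$ lie in $(0,1)$ for $M_1$ and $M_4$, and in $(-\frac12,\frac12)$ for $M_2$. These three maps are bijective by (M1). For $M_3$ the real parts are positive, so the $L$-factors are finite. Thus $M_3$ is induced from a nonzero multiple $m$ of the standard operator $a_+\times b_-\to b_-\times a_+$, which is regular and nonzero. The composite
\begin{equation}\label{eq:evm}
a_+\times b_-\xrightarrow{\ m\ }b_-\times a_+\longrightarrow b_-\otimes a_+
\end{equation}
with evaluation at the identity has dense image. Indeed the image is nonzero and stable under the Levi subgroup, which acts irreducibly.

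The pairing $B$ is an integral over the flag variety of $\GL(L)$. So $C(\bar f,\Phi)$ involves only the values of $\bar f$ at flags $Y_0'\subset L'\subset Y_0'^\perp$ with $Y_0'\in\bU Y_0$. The operator $M_4$ acts only on the middle step of a flag. Hence $C(M_4\,\cdot\,,\Phi)$ is a nonzero continuous form on $b_+a_-b_-a_+$ that depends only on the restriction of a section to the compact manifold
\[
Z=\{\,Y_0'\subset Y\subset Y_0'^\perp \ :\ Y_0'\in\bU Y_0,\ Y/Y_0'\simeq X\,\}.
\]

The last step of such a flag is determined by the first. Therefore $Z$ embeds in the variety of shorter flags $Y_0'\subset Y$, which is the variety on which the sections of $b_+\times a_-\times(a_+\times b_-)$ live. Choose a smooth lift to $\bG$ of a small open subset of $Z$. Along it we may prescribe such a section to be any test function times any vector. Applying $M_3$ and restricting to $Z$ replaces that vector by its image under~\eqref{eq:evm}. So the image of $M_3$ restricts to a dense space of sections on $Z$, and $C(M_4M_3\,\cdot\,,\Phi)\neq0$.
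\end{proof}

\section{The local theory: unramified periods}\label{sec:unram}

In this section $v$ is a good place, again dropped from the notation. Let $\varpi$ be a uniformizer of $F_v$ and $q$ the order of its residue field.

\subsection{Uniqueness}

\begin{lemma}\label{lemma:unique}
Let $\Pi$ be an irreducible unramified representation of $\GL(V)$. The space of invariant forms on $\Pi$ has dimension at most one. It is zero if $V$ has no self-dual lattice.
\end{lemma}

\begin{proof}
At a split place self-dual lattices exist, and the bound is~\cite[Theorem~B]{Sun}. Let $v$ be inert and let $\ell$ be an invariant form. The translates of the spherical vector span $\Pi$. They are indexed by the lattices $\Lambda'\subset V$, and we denote them by $\varphi_{\Lambda'}$.

Each $\Lambda'$ has an orthogonal basis $(e_i')$. Let $m(\Lambda')=(m_1\ge\dots\ge m_n)$ be the valuations of the form on this basis. This is the relative position of $\Lambda'$ and its dual, and it determines the $\U(V)$-orbit of $\Lambda'$. The compact torus $\prod_i\U(Ee_i')$ fixes $\varphi_{\Lambda'}$. By (W4), $\ell(\varphi_{\Lambda'},\cdot)$ is zero unless all $m_i$ are even. In that case it is a multiple of $\pair{\phi_{\Lambda''},\cdot}$, where $\Lambda''$ is the self-dual lattice with basis $(\varpi^{-m_i/2}e_i')$. This proves the second assertion.

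Fix a self-dual lattice $\Lambda$ with an orthogonal basis. By the above, $\ell$ is determined by the numbers $\ell_\nu=\ell(\varphi_{\varpi^\nu\Lambda},\phi_\Lambda)$ for dominant $\nu\in\mathbb{Z}^n$.

The sum of $\varphi_{\Lambda'}$ over the lattices in position $\nu$ relative to $\Lambda$ is a multiple of $\varphi_\Lambda$. For such a lattice, $\Lambda$ is in position $\nu$ relative to the dual of $\Lambda'$. Hence $m(\Lambda')\le2\nu$ in the dominance order. If equality holds, only one lattice has these two relative positions, because the leading structure constant of the Hecke algebra is $1$. Then $\Lambda=\Lambda''$, so $\ell(\varphi_{\Lambda'},\phi_\Lambda)=\ell_\nu$. Thus a positive multiple of $\ell_\nu$ is a combination of $\ell_0$ and the $\ell_{\nu'}$ with $\nu'<\nu$. By induction, $\ell_0=0$ implies $\ell=0$.
\end{proof}

\subsection{The open period of a principal series}
Let $V$ have dimension $r$, and let $e_1,\dots,e_r$ be an orthogonal basis of a self-dual lattice $\Lambda$. Let $P_0\subset\GL(V)$ be the corresponding Borel subgroup. Put $T=\prod_i\U(Ee_i)$, and let $K_U$ be the stabilizer of $\Lambda$ in $\U(V)$.

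Let $\chi=(\chi_1,\dots,\chi_r)$ with $\chi_i=\chi_i^0\abs{\cdot}^{s_i}$, where the $\chi_i^0$ are unramified unitary characters of $E_v^\times$. Its restriction to $T$ does not depend on the $s_i$. By (W3) and (W4),
\[
i(\chi):=\int_T\chi(t)\overline{\pair{\omega_V(t)\phi_\Lambda,\phi_\Lambda}}\rd t
=\prod_{i=1}^r\frac{L(\frac12,\chi_i\chi_i^{-\sfc}\mu^{-1})}{L(1,\eta)}\neq0 .
\]
At an inert place both sides are $1$, and at a split place one sums a geometric series. By Lemma~\ref{lemma:unique} in dimension one, there is a unique invariant form $\ell^T$ on $\chi$ with $\ell^T(\phi_\Lambda)=1$, and
\begin{equation}\label{eq:torus}
\int_T\chi(t)\overline{\pair{\omega_V(t)\phi,\phi'}}\rd t=i(\chi)\,\ell^T(\phi)\overline{\ell^T(\phi')}.
\end{equation}
Let $\ell_\chi$ be the open period on $\Ind\chi$ attached to $\ell^T$. By~\eqref{eq:torus},
\begin{equation}\label{eq:ellchi}
\ell_\chi(f,\phi)=i(\chi)^{-1}\int_{\U(V)}f(h)\overline{\pair{\omega_V(h)\phi,\phi_\Lambda}}\rd h .
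\end{equation}
Let $f_\chi$ be the spherical vector with $f_\chi(1)=1$, and put $c(\chi)=\ell_\chi(f_\chi,\phi_\Lambda)$.

\begin{prop}\label{prop:c}
There is $\epsilon>0$ such that~\eqref{eq:ellchi} converges absolutely when $\Re(s_i-s_{i+1})>-\epsilon$ for all $i$. In this range
\begin{equation}\label{eq:c}
c(\chi)=\prod_{i<j}\frac{L(\frac12,\chi_i\chi_j^{-\sfc}\mu^{-1})}{L(1,\chi_i\chi_j^{-1})}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Convergence.} The image of $K_U$ in $P_0\bs\GL(V)$ is open. So $\int_{K_U}\abs{f_\chi(kh)}\rd k$ is bounded by a multiple of the spherical function of $\GL(V)$ with parameter $\Re s$. By~\eqref{eq:conv}, the integral converges when $\Re s$ is near $0$.

For $h\in\U(V)$ we have
\[
f_\chi(h)=f_{\chi^0}(h)\prod_{i<r}d_i(h)^{s_i-s_{i+1}},
\]
where $d_i(h)$ is the absolute value of the determinant of the lattice $h\Lambda\cap\mathrm{span}(e_1,\dots,e_i)$ in the basis $e_1,\dots,e_i$. This lattice is integral, so $d_i(h)\le1$. All $d_i(h)$ equal $1$ exactly when all these lattices are self-dual, that is, when $h\in TK_U$.

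This gives convergence in the stated range. It also shows that $c(\chi)$ is a power series in the variables $q^{s_{i+1}-s_i}$, with constant term $1$, converging on a polydisc of radius greater than $1$.

\emph{The case $r=2$, $v$ inert.} Put $x=\chi_1\chi_2^{-1}(\varpi)$. For $d\geq1$ there are $(q+1)q^{2d-1}$ self-dual lattices $h\Lambda$ in position $(d,-d)$ relative to $\Lambda$. Each has a basis $\varpi^de,\varpi^{-d}e'$, where $e,e'$ is a hyperbolic basis of $\Lambda$. Both coordinates of $e_1$ in the basis $e,e'$ are units, so $f_\chi(h)=x^dq^{-2d}$. Since $\mu(\varpi)=-1$, the Schr\"odinger model gives $\pair{\omega_V(h)\phi_\Lambda,\phi_\Lambda}=(-q)^{-d}$. Hence
\[
c(\chi)=1+(1+q^{-1})\sum_{d\geq1}(-x/q)^d=\frac{1-xq^{-2}}{1+xq^{-1}},
\]
which is~\eqref{eq:c}.

\emph{The case $r=2$, $v$ split.} Write $\chi_i=(\alpha_i,\alpha_i')$, so that $f_\chi(h)=f_\alpha(h)f_{\alpha'}({}^th^{-1})$ on $\GL_2(F_v)$. Put
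\[
\nu_i=\alpha_i\alpha_i'^{-1}\mu_w^{-1}\abs{\cdot}_F^{1/2},\qquad A_i=\nu_i(\varpi),\qquad
A'=(qA_2)^{-1},\qquad x=\alpha_1'\alpha_2'^{-1}(\varpi).
\]
By (W3),
\[
\ell^T(\phi)=(1-A_1)(1-A_2)\int\overline{\phi(y)}\nu_1(y_1)\nu_2(y_2)\rd^\times y .
\]
By the Iwasawa decomposition, $c(\chi)$ is an integral over $h=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ with $t\in F_v$. The set $\abs{t}_F\le1$ contributes $1$. If $\abs{t}_F=q^d$ with $d\ge1$, then $f_\chi(h)=(x/q)^d$. Separating the valuations $j\geq d$ and $j<d$ of $y_1$, we find
\[
\ell^T(\omega_V(h)\phi_\Lambda)=A_1^d+\frac{(1-A_1)(1-A_2)}{1-q^{-1}}\sum_{j=0}^{d-1}A_1^jA'^{\,d-j}.
\]
Summing over $d$ gives
\[
c(\chi)=1+\frac{(1-q^{-1})xA_1}{1-xA_1}+\frac{(1-A_1)(1-A_2)xA'}{(1-xA_1)(1-xA')}
=\frac{(1-xq^{-1})(1-xA_1A')}{(1-xA_1)(1-xA')}.
\]
This is~\eqref{eq:c}, because
\[
xA_1A'=\frac{\alpha_1\alpha_2^{-1}(\varpi)}{q},\qquad
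xA_1=\frac{\alpha_1\alpha_2'^{-1}\mu_w^{-1}(\varpi)}{q^{1/2}},\qquad
xA'=\frac{\alpha_1'\alpha_2^{-1}\mu_w(\varpi)}{q^{1/2}} .
\]

\emph{The general case.} Let $R(\chi)$ be the left side of~\eqref{eq:c} divided by the right side. After shrinking $\epsilon$, it is holomorphic and bounded in the stated range. It tends to $1$ as all $\Re(s_i-s_{i+1})$ tend to $+\infty$.

Let $\chi$ be unitary and fix $i$. By induction in stages, $\ell_\chi$ is the open period attached to $\ell_{(\chi_i,\chi_{i+1})}$ on the plane spanned by $e_i,e_{i+1}$ and to the normalized forms on the other lines. By Lemma~\ref{lemma:unique}, $\ell_{(\chi_i,\chi_{i+1})}/c(\chi_i,\chi_{i+1})$ is the only invariant form on $\chi_i\times\chi_{i+1}\simeq\chi_{i+1}\times\chi_i$ with value $1$ on the spherical vectors. So $c(\chi)/c(\chi_i,\chi_{i+1})$ is symmetric in $\chi_i$ and $\chi_{i+1}$. By the case $r=2$, so is $R$. Thus $R(w\chi)=R(\chi)$ for all permutations $w$ and all unitary $\chi$.

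Now fix $\chi^0$. The functions $s\mapsto R(w\chi)$ are defined on convex tubes that cover $\C^r$. Each tube contains the imaginary axis, where the functions agree. They glue to a bounded entire function, which is therefore the constant $1$.
\end{proof}

\subsection{Two consequences}

\begin{prop}\label{prop:Iunram}
Let $V$ have dimension $n$ and a self-dual lattice $\Lambda$, and let $\Pi\in\cR_v$ be unramified. Let $\varphi\in\Pi$ and $\varphi^\vee\in\Pi^\vee$ be fixed by $\GL(\Lambda)$, with $\pair{\varphi,\varphi^\vee}=1$. Then $\cI^\#(\varphi,\varphi^\vee,\phi_\Lambda,\phi_\Lambda)=1$.
\end{prop}

\begin{proof}
By holomorphy we may assume that $\Pi=\Ind\chi$ with $\chi$ unitary. The inner product on $\Pi$ is an integral over $P_0\bs\GL(V)$, and hence a sum of integrals over the open $\U(V)$-orbits. These orbits correspond to the classes of orthogonal decompositions of $V$ into lines.

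We insert this expression in $\cI_v$. The resulting integral converges absolutely by~\eqref{eq:conv}, and we integrate first over the stabilizing torus. By (W4), an orbit contributes zero unless all its lines have self-dual lattices. Only the orbit of $P_0$ remains. By~\eqref{eq:torus} we obtain
\[
\cI_v(\varphi,\varphi^\vee,\phi_\Lambda,\phi_\Lambda)=m_0\,i(\chi)\,c(\chi)\overline{c(\chi)},
\]
where $m_0$ is the mass of the image of $K_U$ for the $\GL(\Lambda)$-invariant probability measure on $P_0\bs\GL(V)$. By Hensel's lemma $m_0$ can be computed over the residue field, which gives
\[
m_0=\frac{\Delta_{U,v}^{-1}L(1,\eta)^n}{\Delta_{G,v}^{-1}\zeta_{E_v}(1)^n}.
\]
Complex conjugation exchanges $i$ and $j$ in~\eqref{eq:c}. The product is therefore
\[
\frac{\Delta_{G,v}}{\Delta_{U,v}}\cdot\frac{\cL(\frac12,\Pi)}{L(1,\Pi\times\Pi^\vee)},
\]
as required.
\end{proof}

We return to the notation of Subsection~\ref{subsec:double}.

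\begin{prop}\label{prop:Junram}
Let $\Lambda_i\subset V_i$ be self-dual lattices, $K=\GL(\Lambda_1\oplus\Lambda_2)$ and $\Phi=\phi_{\Lambda_1\oplus\Lambda_2}$. Let $\Pi\in\cR_v$ be unramified and let $f\in I(\frac12)$ be fixed by $K$. For every invariant form $\ell$ on $\Pi\otimes\Pi'$ we have, as power series in $q^{-s}$,
\[
J_\ell(f_s,\Phi)=\frac{L(s+\frac12,\Pi\times\Pi^\vee)}{\cL(s+1,\Pi)}\,\ell(f(1),\Phi).
\]
\end{prop}

\begin{proof}
On $\bU$ the function $e^H$ is the function $d_n\le1$ from the proof of Proposition~\ref{prop:c}. Its level sets in $(\U(V_1)\times\U(V_2))\bs\bU$ are compact, since each is defined by fixing a nonzero absolute value of the Gram determinant on the Grassmannian. So each coefficient of the power series is a finite combination of values $\ell(m f(1),\Phi')$, with $m$ in the Levi subgroup. The elements $m$, $\Phi'$ and the coefficients do not depend on $\Pi$.

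By Propositions~\ref{prop:local} and~\ref{prop:Iunram}, $\cI^\#(\cdot,\varphi^\vee,\cdot,\phi_{\Lambda_1})$ is an invariant form on $\Pi$ that is holomorphic in $\lambda$ and equals $1$ on the spherical vectors. The same holds for $\Pi'$. By Lemma~\ref{lemma:unique}, $\ell$ is a multiple of the product of these two forms. It therefore suffices to treat $\Pi=\Ind\chi$ with $\chi$ unitary.

Then $\Pi'=\Ind\chi'$ with $\chi_j'=\chi_j^\sfc\mu$, and we may take $\ell=\ell_\chi\otimes\ell_{\chi'}$. For $\Re s\ge0$, induction in stages and Proposition~\ref{prop:c} give
\[
\frac{J_\ell(f_s,\Phi)}{\ell(f(1),\Phi)}=\frac{c(\chi\abs{\cdot}^{s/2},\chi'\abs{\cdot}^{-s/2})}{c(\chi)c(\chi')}
=\prod_{i,j}\frac{L(s+\frac12,\chi_i\chi_j'^{-\sfc}\mu^{-1})}{L(s+1,\chi_i\chi_j'^{-1})}.
\]
Since $\chi_j'^{-\sfc}\mu^{-1}=\chi_j^{-1}$, this is the assertion.
\end{proof}

\section{The global theory: periods of pseudo-Eisenstein series}\label{sec:global}

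We now use the notation of Subsection~\ref{subsec:double} globally. We assume that either $V_1=V_2$ or $V_1\not\simeq V_2$. In the second case $\bV$ has no Lagrangian, by Witt's theorem.

We fix factorizable $f\in I(\frac12)$ and $\Phi\in\omega$, and write $\theta(h)=\theta(h,\Phi)$. Let $S$ be a large finite set of places, outside which all places are good and all data are unramified. We regard sections of $I(s)$ and $\bar I(s)$ as scalar functions by evaluating cusp forms at the identity. All functions on $\bG(\bA)$ are restricted to the subgroup $\bG(\bA)^1$ where $\abs{\det}=1$, which contains $\bU(\bA)$.

\subsection{Unfolding}
Let $R$ be $P$ or $\bar P$, with unipotent radical $N_R$, and let $Y_R$ be the subspace that it stabilizes. Let $\Psi$ be a continuous function on $N_R(\bA)R(F)\bs\bG(\bA)^1$. Assume that $\Psi$ is cuspidal along the Levi subgroup and that $\Psi(g)\ll\aabs{g}_R^{-A}$. Put
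\[
E_\Psi(g)=\sum_{\gamma\in R(F)\bs\bG(F)}\Psi(\gamma g).
\]
For any given $A'$, the sum of absolute values is $O(\aabs{g}_\bG^{-A'})$ once $A$ is large enough, cf.~\cite[\S3.4]{BLX1}.

\begin{lemma}\label{lemma:unfold}
For large $A$ we have the absolutely convergent expansion
\begin{equation}\label{eq:unfold}
\int_{[\bU]}E_\Psi(h)\overline{\theta(h)}\rd h
=\sum_{\gamma\in R(F)\bs\bG(F)/\bU(F)}\int_{\bU_Y(F)\bs\bU(\bA)}\Psi(\gamma h)\overline{\theta(h)}\rd h ,
\end{equation}
where $Y=\gamma^{-1}Y_R$ and $\bU_Y$ is its stabilizer. A term vanishes unless $Y$ is nondegenerate or Lagrangian.
\end{lemma}

\begin{proof}
The expansion follows from the above bound and the moderate growth of $\theta$. Suppose that $Y_0=Y\cap Y^\perp$ is neither $0$ nor $Y$. Let $N_0$ be the unipotent radical of the stabilizer of $Y_0$ in $\bU$. It is a normal subgroup of $\bU_Y$, because $Y_0\subset Y\subset Y_0^\perp$.

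The pointwise stabilizer $Z_0$ of $Y_0^\perp$ acts trivially on $Y$ and on $\bV/Y$. So $\Psi(\gamma h)$ is left invariant under $Z_0(\bA)$, and we may replace $\theta$ by its constant term along $Z_0$. By (W2) this constant term is left invariant under all of $N_0(\bA)$. Now
\[
N_0/Z_0=\Hom(Y/Y_0,Y_0)\oplus\Hom(Y^\perp/Y_0,Y_0).
\]
The first summand acts trivially on $\bV/Y$ and maps isomorphically onto the unipotent radical of a proper parabolic subgroup of $\GL(Y)$. The integral over it vanishes by cuspidality.
\end{proof}

For $R=P$, we denote the sum of the nondegenerate terms, formed with $f_s$ in place of $\Psi$, by
\[
\cJ(s)=\sum_{Y\text{ nondegenerate}}\ \int_{\bU_Y(F)\bs\bU(\bA)}f_s(\gamma h)\overline{\theta(h)}\rd h .
\]
The sum runs over the isomorphism classes of $Y$, and $\bU_Y=\U(Y)\times\U(Y^\perp)$. By (W1), the inner integral over $[\bU_Y]$ is the tensor product of the period $\cP_Y$ on $\Pi$ and the analogous period of $\Pi'$ for $Y^\perp$.

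\begin{lemma}\label{lemma:convJ}
For large $\Re s$ the expression $\cJ(s)$ converges absolutely. On each vertical line it is bounded by a continuous seminorm of $f$. The same holds for $R=\bar P$ and sections of $\bar I(s)$ when $-\Re s$ is large.
\end{lemma}

\begin{proof}
Let $y$ be a rational generator of $\wedge^nV_1$, and let $\mathrm{Gr}(y')$ denote the Gram determinant of a decomposable $y'\in\wedge^n\bV$. Write $\gamma h=pk$, with $p$ acting by $a_1$ on $V_1$. Since $\abs{\det\gamma h}=1$, we have $e^{H(\gamma h)}=\abs{\det a_1}$. If $Y$ is nondegenerate, the product formula gives
\[
1=\abs{\mathrm{Gr}(\gamma^{-1}y)}=\abs{\mathrm{Gr}((\gamma h)^{-1}y)}=\abs{\det a_1}^{-2}\abs{\mathrm{Gr}(k^{-1}y)}.
\]
So $H(\gamma h)$ is bounded above, uniformly in $\gamma$ and $h$. On such a region the rapid decay of cusp forms gives $f_s(g)\ll\aabs{g}_P^{-A}$ for large $\Re s$. The implied constant is a continuous seminorm of $f$. The claim follows from the absolute convergence in~\eqref{eq:unfold}. The case of $\bar P$ is symmetric.
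\end{proof}

\subsection{The limit formula}
The Gindikin--Karpelevich formula gives
\begin{equation}\label{eq:GK}
M(s)f_s=\frac{\cL^S(s,\Pi)}{\cL^S(s+1,\Pi)}\Big(\bigotimes_{v\in S}M_v(s)f_{v,s}\Big)\otimes\bar f^S_s ,
\end{equation}
where $\bar f_s^S$ is the normalized spherical section. This is holomorphic at $s=\frac12$. Indeed $\cL(s,\Pi)$ and the operators $\cL(s,\Pi_v)^{-1}M_v(s)$ are holomorphic there, and $\cL^S(\frac32,\Pi)\neq0$.

If $V_1=V_2$, let $\mathcal{C}(f,\Phi)$ be the closed period of $M(\frac12)f$, defined as in Section~\ref{sec:closed} by an integral over $Q(\bA)\bs\bU(\bA)$. The Levi quotient of $Q$ is $G$. So~\eqref{eq:tamagawa} and~\eqref{eq:GK} give
\begin{equation}\label{eq:globalC}
\mathcal{C}(f,\Phi)=\frac{\Delta_G^S}{\Delta_\bU^S}\cdot\frac{\cL(\frac12,\Pi)}{\cL^S(\frac32,\Pi)}\prod_{v\in S}C_v(M_v^\flat f_v,\Phi_v).
\end{equation}
If $V_1\not\simeq V_2$, put $\mathcal{C}(f,\Phi)=0$.

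Fix a large $\sigma>0$. There is a holomorphic function $D$ near the strip $\abs{\Re s}\le\sigma$, with $D(\frac12)=1$ and $D(-\frac12)=0$, such that
\[
D(s),\qquad D(s)/\cL^S(s+1,\Pi),\qquad D(s)M(s)f_s
\]
are holomorphic and of polynomial growth in the strip. To construct it, multiply $(s+\frac12)\cL^S(s+1,\Pi)$ by polynomials in $s$ and in the $q_v^{-s}$ that clear all poles, using~\eqref{eq:GK} and (M2). Then divide by the leading term at $s=\frac12$. The division creates no pole, since $M(s)f_s$ and $1/\cL^S(s+1,\Pi)$ are holomorphic at that point. For $t>0$ put
\[
\beta_t(s)=D(s)\exp\big((s-\half)^2+t(s-\half)\big).
\]

\begin{prop}\label{prop:limit}
We have
\[
\lim_{t\to+\infty}\frac1{2\pi i}\int_{\Re s=\sigma}\beta_t(s)\cJ(s)\rd s=\mathcal{C}(f,\Phi).
\]
\end{prop}

\begin{proof}
Define
\[
\Psi=\frac1{2\pi i}\int\beta_t(s)f_s\rd s,\qquad \Psi'=\frac1{2\pi i}\int\beta_t(s)M(s)f_s\rd s ,
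\]
where the integrals are over any vertical line in the strip. Moving the line to $\Re s=\pm\sigma$ shows that $\Psi$ and $\Psi'$ satisfy the hypotheses of Lemma~\ref{lemma:unfold}, for $P$ and $\bar P$ respectively.

We claim that $E_\Psi=E_{\Psi'}$. Using the line $\Re s=\sigma$, we get $\int_{\bar N(\bA)}\Psi(ng)\rd n=\Psi'(g)$. The global intertwining operator $\bar I(s)\to I(s)$ is inverse to $M(s)$~\cite[IV.1.10]{MW2}. Using the line $\Re s=-\sigma$, we therefore get $\int_{N(\bA)}\Psi'(ng)\rd n=\Psi(g)$.

Let $w\in\bG(F)$ exchange $V_1$ and $L$. By cuspidality, only two Bruhat cells contribute to the constant terms of $E_\Psi$ and $E_{\Psi'}$ along $P$. Both constant terms equal $\Psi(g)+\Psi'(wg)$. The square integrable function $E_\Psi-E_{\Psi'}$ thus has zero constant term along $P$ and along its conjugate $\bar P$. It is then orthogonal to both $E_\Psi$ and $E_{\Psi'}$, which proves the claim.

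We now compare the two expansions~\eqref{eq:unfold}. By Lemma~\ref{lemma:convJ}, the nondegenerate terms for $\Psi$ add up to the integral in the proposition. For $\Psi'$ we compute them on the line $\Re s=-\sigma$, and the same lemma shows that their sum is $O(e^{-t(\sigma+1/2)})$. If $V_1\not\simeq V_2$ there are no other terms, and we are done.

If $V_1=V_2$, the Lagrangians form a single $\bU(F)$-orbit. For $\Psi'$ we represent it by $\gamma=1$. Integration over the unipotent radical of $Q$ replaces $\theta(h)$ by $\ev(\omega(h)\Phi)$. Let $m(a)$ be the element of a Levi subgroup of $Q$ that acts by $a$ on $L$. The Lagrangian term is then
\[
\int_{Q(\bA)\bs\bU(\bA)}\Big(\int_{[G]}\Psi'(m(a)h)\,\mu(\det a)^{-1}\abs{\det a}^{\frac12-n}\rd a\Big)\overline{\ev(\omega(h)\Phi)}\rd h .
\]
If a section of $\bar I(s)$ has the value $\varphi\otimes\varphi'^\dag$ at $h$, its scalar value at $m(a)h$ is
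\[
\mu(\det a)\abs{\det a}^{n-s}\,\varphi(a^{*-1})\overline{\varphi'(a^{*-1})}.
\]
By Mellin inversion, the integral over $A_G^\infty$ picks out the value at $s=\frac12$. The integral over $A_G^\infty\bs[G]$ is the pairing $B$. So the term equals $\beta_t(\frac12)\mathcal{C}(f,\Phi)=\mathcal{C}(f,\Phi)$.

For $\Psi$ we take $\gamma=w$. The same computation applies with $n+s$ in place of $n-s$. It gives a multiple of $\beta_t(-\frac12)=0$. Letting $t\to+\infty$ proves the proposition.
\end{proof}

\subsection{Synthesis of the results: the proofs of the main theorems}

We apply Proposition~\ref{prop:limit} to sections supported on one open orbit. Let $\varphi,\varphi'\in\Pi$ be factorizable and put $x=\varphi\otimes\varphi'^\dag$. Let $\ell$ be the period of $\Pi\otimes\Pi'$ over $[\U(V_1)\times\U(V_2^-)]$. By (W1),
\begin{equation}\label{eq:ellglobal}
\ell(x,\phi\otimes\overline{\phi'})=\cP_{V_1}(\varphi,\phi)\overline{\cP_{V_2}(\varphi',\phi')}.
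\end{equation}
For $v\in S$ take $f_v=f_{\xi_v,x_v}$, and put $\xi=\otimes_{v\in S}\xi_v$. For $v\notin S$ take the spherical section with $f_v(1)=x_v$.

\begin{prop}\label{prop:main}
For this choice of $f$,
\[
\frac{(\Delta_U^S)^2}{\Delta_\bU^S}\cdot\frac{\Res_{s=1}L^S(s,\Pi\times\Pi^\vee)}{\cL^S(\frac32,\Pi)}\,\ell(x,\omega(\xi)\Phi)=\mathcal{C}(f,\Phi).
\]
\end{prop}

\begin{proof}
Consider the term of $\cJ(s)$ indexed by some $Y\not\simeq V_1$. By the Hasse principle, $Y_v\not\simeq V_{1,v}$ for some $v$. If $v\in S$, then $f_v$ vanishes on $\gamma\bU(F_v)$. If $v\notin S$, then $Y_v$ has no self-dual lattice, so $\cP_Y=0$ by Lemma~\ref{lemma:unique}. Thus only $Y=V_1$ contributes.

That term is the adelic open period attached to $\ell$. With the other variables fixed, $\ell$ is an invariant form on $\Pi_v\otimes\Pi'_v$ for each $v\notin S$. We apply Proposition~\ref{prop:Junram} at these places one at a time and pass to the limit, using Lemma~\ref{lemma:convJ}. With~\eqref{eq:tamagawa} this gives, for large $\Re s$,
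\[
\cJ(s)=\frac{(\Delta_U^S)^2}{\Delta_\bU^S}\cdot\frac{L^S(s+\frac12,\Pi\times\Pi^\vee)}{\cL^S(s+1,\Pi)}\,J_S(s).
\]
Here $J_S(s)$ is the integral over the places in $S$. Its integrand has compact support, so it is entire and bounded in vertical strips. By~\eqref{eq:test}, $J_S(\frac12)=\ell(x,\omega(\xi)\Phi)$.

In Proposition~\ref{prop:limit}, move the line of integration to $\Re s=0$. The function $\beta_t(s)/\cL^S(s+1,\Pi)$ is holomorphic, so the only possible pole crossed is a simple one at $s=\frac12$. Its residue is the left side of the asserted identity. The remaining integral is $O(e^{-t/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:II}]
Take $V_1=V_2=V$. Tamagawa measures do not depend on the rational volume forms, so we may use the form on $\bar N$ from Proposition~\ref{prop:local}. Proposition~\ref{prop:main}, \eqref{eq:globalC} and~\eqref{eq:local} give
\[
\ell(x,\omega(\xi)\Phi)=\frac{\Delta_G^S}{(\Delta_U^S)^2}\cdot\frac{\cL(\frac12,\Pi)}{\Res_{s=1}L^S(s,\Pi\times\Pi^\vee)}\prod_{v\in S}\cI_v^\flat(x_v,\omega(\xi_v)\Phi_v).
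\]
The vectors $\omega(\xi_v)\Phi_v$ span $\omega_v$. So we may replace $\omega(\xi)\Phi$ by $\phi\otimes\overline{\phi'}$ and use~\eqref{eq:ellglobal}.

By~\eqref{eq:tamagawa}, one factor $(\Delta_U^S)^{-1}$ converts the measures at $S$ into those used in the theorem. The remaining constants normalize $\cI_v^\flat$ to $\cI_v^\#$ for $v\in S$. For $v\notin S$ we have $\cI_v^\#=1$ by Proposition~\ref{prop:Iunram}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GGP}]
By Theorem~\ref{thm:II}, (2) implies (1).

Assume (1), and take any space $V_1=V_2$. By Proposition~\ref{prop:nonzero} and~\eqref{eq:globalC}, we can choose $f$ and $\Phi$ with $\mathcal{C}(f,\Phi)\neq0$. By Proposition~\ref{prop:limit}, $\cJ(s)$ is not identically zero. Some term of it is therefore nonzero, and then $\cP_Y\neq0$ for the corresponding space $Y$. This proves (2).

Finally let $V_1\not\simeq V_2$. Then $\mathcal{C}(f,\Phi)=0$, and Proposition~\ref{prop:main} shows that $\ell=0$. By~\eqref{eq:ellglobal}, one of $\cP_{V_1}$ and $\cP_{V_2}$ vanishes. This proves the uniqueness.
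\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:pos}]
Let $\Pi_v$ be tempered. We first show that $\cI_v(\varphi,\varphi,\phi,\phi)\geq0$. By continuity we may assume that $\varphi$ is finite under a maximal compact subgroup. By~\cite{CHH}, its diagonal matrix coefficient is a pointwise limit of sums of diagonal coefficients of functions $\zeta\in C_c(G(F_v))$ in the regular representation. These sums can be taken to be bounded by a fixed multiple of $\Xi$. For such a function $\zeta$ the integral is
\[
\int_{G(F_v)/\U(V)(F_v)}\Big\lVert\int_{\U(V)(F_v)}\overline{\zeta(gu)}\,\omega_V(u)\phi\rd u\Big\rVert^2\rd g\geq0 .
\]
The claim follows from~\eqref{eq:conv} and dominated convergence.

The factor $\cL(s,\Pi_v)$ is real for real $s$, because $\mu^\sfc=\mu^{-1}$. It has no zero or pole for $s>0$ and is positive for large $s$. So $\cL(\frac12,\Pi_v)>0$, and $\cI_v^\#(\varphi,\varphi,\phi,\phi)\ge0$.

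Now suppose that $\cL(\frac12,\Pi)\neq0$, and let $V$ be the space of Theorem~\ref{thm:GGP}. By Theorem~\ref{thm:II}, at each place listed in the corollary there are vectors with $\cI_v^\#(\varphi_v,\varphi_v,\phi_v,\phi_v)\neq0$. This value is positive by the above. At every other place $V_v$ has a self-dual lattice by Lemma~\ref{lemma:unique}, and spherical vectors give the value $1$. The numbers $\Delta_G$, $\Delta_U$ and $\Res_{s=1}L(s,\Pi\times\Pi^\vee)$ are positive. So Theorem~\ref{thm:II} gives $\cL(\frac12,\Pi)>0$.
\end{proof}

\begin{thebibliography}{BPLZZ}

\bibitem[BPC]{BPC} R.~Beuzart-Plessis and P.-H.~Chaudouard, \emph{The global Gan--Gross--Prasad conjecture for unitary groups. II. From Eisenstein series to Bessel periods}, Forum Math. Pi 13 (2025).

\bibitem[BPCZ]{BPCZ} R.~Beuzart-Plessis, P.-H.~Chaudouard and M.~Zydor, \emph{The global Gan--Gross--Prasad conjecture for unitary groups: the endoscopic case}, Publ. Math. IH\'ES 135 (2022).

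\bibitem[BPLZZ]{BPLZZ} R.~Beuzart-Plessis, Y.~Liu, W.~Zhang and X.~Zhu, \emph{Isolation of cuspidal spectrum, with application to the Gan--Gross--Prasad conjecture}, Ann. of Math. 194 (2021).

\bibitem[BLX1]{BLX1} P.~Boisseau, W.~Lu and H.~Xue, \emph{The global Gan--Gross--Prasad conjecture for Fourier--Jacobi periods on unitary groups I: Coarse expansions of the relative trace formulae}, arXiv preprint (2024).

\bibitem[BLX3]{BLX3} P.~Boisseau, W.~Lu and H.~Xue, \emph{The global Gan--Gross--Prasad conjecture for Fourier--Jacobi periods on unitary groups III: Proof of the main theorems}, arXiv:2601.01738.

\bibitem[CS]{CS} W.~Casselman and J.~Shalika, \emph{The unramified principal series of $p$-adic groups II. The Whittaker function}, Compositio Math. 41 (1980).

\bibitem[CHH]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

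\bibitem[DM]{DM} J.~Dixmier and P.~Malliavin, \emph{Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables}, Bull. Sci. Math. 102 (1978).

\bibitem[FLO]{FLO} B.~Feigon, E.~Lapid and O.~Offen, \emph{On representations distinguished by unitary groups}, Publ. Math. IH\'ES 115 (2012).

\bibitem[GGP1]{GGP1} W.~T.~Gan, B.~H.~Gross and D.~Prasad, \emph{Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups}, Ast\'erisque 346 (2012).

\bibitem[GGP2]{GGP2} W.~T.~Gan, B.~H.~Gross and D.~Prasad, \emph{Twisted GGP problems and conjectures}, Compos. Math. 159 (2023). Numbering follows arXiv:2204.10108.

\bibitem[GS]{GS} S.~Gelbart and F.~Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. 14 (2001).

\bibitem[II]{II} A.~Ichino and T.~Ikeda, \emph{On the periods of automorphic forms on special orthogonal groups and the Gross--Prasad conjecture}, Geom. Funct. Anal. 19 (2010).

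\bibitem[JLR]{JLR} H.~Jacquet, E.~Lapid and J.~Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. 12 (1999).

\bibitem[JS]{JS} H.~Jacquet and J.~Shalika, \emph{On Euler products and the classification of automorphic representations I, II}, Amer. J. Math. 103 (1981).

\bibitem[Ku]{Kudla} S.~Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).

\bibitem[LR]{LR} E.~Lapid and S.~Rallis, \emph{On the nonnegativity of $L(\frac12,\pi)$ for $\mathrm{SO}_{2n+1}$}, Ann. of Math. 157 (2003).

\bibitem[LWZ]{LWZ} W.~Lu, D.~Wang and Z.~Zhang, \emph{Central values of Asai $L$-functions and twisted Gan--Gross--Prasad conjecture}, preprint (2025).

\bibitem[MOY]{MOY} N.~Matringe, O.~Offen and C.~Yang, \emph{Intertwining periods, $L$-functions and local-global principles for distinction of automorphic representations}, preprint (2025).

\bibitem[MW1]{MW1} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup. 22 (1989).

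\bibitem[MW2]{MW2} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113, 1995.

\bibitem[PSR]{PSR} I.~Piatetski-Shapiro and S.~Rallis, \emph{$L$-functions for the classical groups}, in Lecture Notes in Math. 1254, Springer, 1987.

\bibitem[Sun]{Sun} B.~Sun, \emph{Multiplicity one theorems for Fourier--Jacobi models}, Amer. J. Math. 134 (2012).

\bibitem[Wal]{Wal} N.~Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\bibitem[Wa]{Wang} D.~Wang, \emph{Twisted GGP conjecture for unramified quadratic extensions}, arXiv preprint (2023).

\end{thebibliography}

\end{document}
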